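# Hamilton cycles in every core, and the longest cycle at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bollobás, Cooper, Fenner and Frieze on packing Hamilton cycles in the $k$-core of the random graph process, for every $k\ge3$. In particular, the 3-core is Hamiltonian from the moment it appears. We also prove that the length of the longest cycle in $G(n,c/n)$, divided by $n$, converges for every $c>1$. This was known only for $c\ge20$.

## 1. Results

A graph on $N$ vertices has property $\mathcal A_k$ if it contains $\lfloor (k-1)/2\rfloor$ edge-disjoint Hamilton cycles and, when $k$ is even, a further edge-disjoint matching of size $\lfloor N/2\rfloor$. Let $(G_t)$ be the random graph process on $n$ vertices. Let $G^{\delta\ge k}_{n,m}$ be uniform among graphs with $n$ vertices, $m$ edges and minimum degree at least $k$. We write whp for "with probability tending to 1".

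Bollobás, Cooper, Fenner and Frieze [7] proved that $G^{\delta\ge k}_{n,m}$ whp has $\mathcal A_k$ when $m/n$ exceeds a constant of order $k^3$. They conjectured that the $k$-core of $G_t$ has $\mathcal A_k$ whenever it is nonempty. The best previous results are these.

- Krivelevich, Lubetzky and Sudakov [14] proved that the core is Hamiltonian for $k\ge15$, and has $\lfloor(k-3)/2\rfloor$ edge-disjoint Hamilton cycles for large $k$.
- Anastos [2] treated $k\ge4$, with the last Hamilton cycle replaced by a 2-factor for odd $k$, and with an almost perfect matching for even $k$.
- Anastos and Frieze [5] proved that $G^{\delta\ge3}_{n,cn}$ is Hamiltonian for $c\ge2.67$. The newborn 3-core has only about $1.79$ edges per vertex.

The next two theorems settle the conjecture and the two corresponding problems in Frieze's survey [11, §2.3].

**Theorem 1.** Fix $k\ge3$. Whp, simultaneously for all $t$, the $k$-core of $G_t$ is empty or has $\mathcal A_k$.

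**Theorem 2.** Fix $k\ge3$ and let $m/n\to c\in(k/2,\infty)$. Then $G^{\delta\ge k}_{n,m}$ whp has $\mathcal A_k$.

Below minimum degree three, the natural question concerns the length $\operatorname{circ}(G)$ of a longest cycle. Ajtai, Komlós and Szemerédi [1] proved that it is linear in $G(n,c/n)$ for $c>1$. Anastos and Frieze [6] proved that $\operatorname{circ}/n$ converges for large $c$, and Anastos [4] extended this to $c\ge20$.

We cover all $c>1$, and identify the limit with that of a linear program. Write $x(v)=\sum_{e\ni v}x_e$ and
$$\operatorname{LP}(G)=\max\Big\{\sum_e x_e:\ 0\le 2x_e\le x(v)\le2\text{ whenever }v\in e\Big\}.$$

**Theorem 3.** There is a continuous function $f$ on $(1,\infty)$ such that, for every $c>1$ and $G=G(n,c/n)$, both $\operatorname{circ}(G)/n$ and $\operatorname{LP}(G)/n$ converge in probability to $f(c)$.

**Methods.** At minimum degree three, Pósa rotations [18] need not branch, so the usual expansion argument fails. We start from a 2-factor and merge its cycles, as is done for digraphs [8]. Occasional random edges turn the rotation walk into a supercritical branching process. Rotating backwards from each cycle gives it a large set of targets, and hitting any target absorbs the cycle.

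For Theorem 3 we relax a cycle to a union of cycles, as in the physics heuristic of [16]. The key step is a fractional repair of loose ends. Section 5, which contains this proof, is independent of the others.

A *$b$-matching* is a subgraph of maximum degree at most $b$. We write $e(U)$ for the number of edges inside $U$, and call $U$ *connected* if it induces a connected graph. Throughout, $n$ is large.

## 2. A perturbation theorem

Fix $B\ge3$ and put
$$\ell=\lfloor \log n/(20B)\rfloor,\qquad \gamma=e^{-10B},\qquad \beta=\gamma/6.$$
An $n$-vertex graph $G$ is *$B$-sparse* if:

- **(S1)** $e(U)\le |U|\,(1+B/\log(n/|U|))$ whenever $1\le|U|\le n/B$;
- **(S2)** for every $u$, it has at most $nB^u$ subtrees with $u$ vertices.

For $W\subseteq V(G)$, the pair $(G,W)$ is *tame* if in addition:

- **(S3)** $|W|\ge(1-\beta)n$, and $|U\setminus W|\le\beta|U|$ for every connected $U$ with $|U|\ge\ell$.

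Tameness passes to spanning subgraphs. Call a cycle *short* if its length is less than $\ell$. Sparse graphs have the following properties.

**(a)** If $|U|\le\gamma n$, then $e(U)\le1.1|U|$. So at minimum degree at least three, every component has more than $\gamma n$ vertices.

**(b)** If $|U|\le10\ell$, then $e(U)\le|U|$. Hence short cycles are at pairwise distance more than $5\ell$, and a connected set $U$ with $|U|\ge\ell$ meets at most $|U|/\ell$ of them. At minimum degree at least three, there are therefore at most $2n/\ell$ vertex-disjoint cycles.

**(c)** Counting stars in (S2) gives $\sum_v d(v)^3=O(n)$. Hence, for fixed $r$, the proportion of vertices within distance $r$ of a set of size $\delta n$ tends to zero with $\delta$.

**(d)** Counting paths in (S2) shows that $o(n^2)$ pairs are at distance less than $\ell$.

Let $R_\rho=R_\rho(W)$ consist of a Poisson$(\rho n)$ number of independent uniform pairs from $W\times W$. We add these as edges, ignoring loops and repetitions. Given $H$ and $W$, we say that $H\cup R_\rho$ *safely* has a property if
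$$\Pr\big((H\cup R_\rho,W)\text{ is tame and the property fails}\big)=O(n^{-3}).$$
We may always assume that $(H,W)$ is tame. Since $R_{\rho+\rho'}$ splits into independent copies of $R_\rho$ and $R_{\rho'}$, safe statements can be applied successively.

**Theorem 4.** Fix $k\ge3$, $B$, and a sufficiently small $\rho>0$. Suppose $H$ has minimum degree at least $k$ and a $(k-1)$-matching with at least $(k-1)n/2-\rho^{3/2}n$ edges. Then $H\cup R_\rho$ safely has $\mathcal A_k$.

In the lemmas below, $\rho\in(0,1)$ is fixed and $H$ has minimum degree at least three.

### 2.1 A 2-factor without short cycles

**Lemma 5.** If $H$ has a 2-matching with at least $n-\gamma^2\rho n/100$ edges, then $H\cup R_\rho$ safely has a 2-factor without short cycles.

*Proof.* Delete one edge from each short cycle of $H$, and call its ends *special*. This removes $o(n)$ edges and leaves a graph $H'$ of girth at least $\ell$. Its degrees are at least three, except that special vertices may have degree two.

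Reveal the random pairs in turn. Add a pair to $H'$ if its ends are at distance at least $\ell$ in $H'$ and it increases the maximum size of a 2-matching. By Chernoff's bound, it suffices to find $\gamma^2n^2/40$ such pairs in $W\times W$ whenever $(H\cup H',W)$ is tame and $H'$ has no 2-factor.

Let $M$ be a maximum 2-matching of $H'$, and put $2-d_M(v)$ tokens at each vertex $v$. There are at least two tokens. If $x$ has a token and $xy\in H'\setminus M$, then $d_M(y)=2$ by maximality. Replacing either edge $yz\in M$ by $xy$ moves the token to $z$. Call $y$ the *pivot*.

Fix one token. Let $S$ be the set of vertices it can reach, $T$ the set of pivots that occur, and $U=S\cup T$. The set $U$ is connected. Each vertex of $T$ has at least three neighbours in $S$. Each vertex of $S$ has at least two neighbours in $T$, or at least one if it is special.

Thus $H'[U]$ contains a cycle or has three leaves, all special. In either case $|U|\ge\ell$, by the girth bound or by (b). So $U$ contains $j\le2|U|/\ell$ special vertices. With $a=|S\setminus T|$, we have
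$$e(U)\ge2a-j,\qquad 2e(U)\ge2a+3|T|-j.$$
Adding twice the second inequality to the first gives $5e(U)\ge6|U|-3j$. By (a), $|U|>\gamma n$.

A vertex of $T\setminus S$ still has its original $M$-edges the first time it is a pivot in a sequence of moves. It is therefore an $M$-neighbour of $S$. Hence $|U|\le3|S|$ and $|S\cap W|\ge\gamma n/6$.

For each position of the first token in $S\cap W$, repeat the argument with a second token. This gives $\gamma^2n^2/36$ ordered pairs of token positions in $W$. By (d), only $o(n^2)$ of them are too close. ∎

### 2.2 Fans

Let $F$ be a 2-factor of $H$ without short cycles. For each $v$, choose a neighbour $\sigma(v)$ with $v\sigma(v)\notin F$. A *$K$-branch* from $x$ is a walk
$$x=x_0,y_0,x_1,\dots,y_{K-1},x_K,\qquad y_i=\sigma(x_i),\quad y_ix_{i+1}\in F.$$
The *fan* $T_K(x)$ is the set of vertices on the $2^K$ branches. It has at most $t_K=3\cdot2^K-2$ vertices, and is *proper* if equality holds.

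**Lemma 6.** Fix $K$. Let $X$ be the vertex set of a family of disjoint paths of $F$, each with at least $L$ vertices, where $L\to\infty$ and $|X|=o(n)$. Then all but $o(|X|)$ vertices of $X$ have a proper fan that is disjoint from the fans of all other vertices of $X$.

We call these vertices *private in $X$*.

*Proof.* Start with the graph $J$ formed by the paths, so that $e(J)-|V(J)|\ge-|X|/L$. For each $x\in X$ in turn, explore its branches breadth first, adding the edges to $J$. Stop and *reject* $x$ as soon as an edge leads to a vertex already in $J$.

Branches do not backtrack. So the stopping edge is new to $J$, unless it is $x\sigma(x)$ and was the stopping edge of an earlier exploration. Each edge can be repeated in this way only once. Thus at least half of the rejections increase $e(J)-|V(J)|$ by one, and no step decreases it.

The final graph has at most $t_K|X|=o(n)$ vertices. By (S1) there are $o(|X|)$ rejections. The fans of the other vertices are proper and pairwise disjoint, and each rejected fan meets at most $t_K$ of them. ∎

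Call $x$ *$K$-good* if its fan is proper, its fan contains neither $F$-neighbour of $x$, and on every branch at least $K/2$ of $x_1,\dots,x_K$ lie in $W$.

**Lemma 7.** Fix $K$. On every path of $F$ with between $\ell$ and $2\ell$ vertices, the proportion of vertices that are not $K$-good is at most $1/K$. Consequently the same holds in $V(H)$.

*Proof.* Apply Lemma 6 to the vertex set $X$ of the path. Suppose $a$ private interior vertices are not good, and choose an offending branch from each. Together with $X$, these branches form a connected set of size $|X|+2Ka$ with at least $Ka/2$ vertices outside $W$. Since $\beta\le1/8$, (S3) gives $a\le|X|/(2K)$. The remaining exceptions number $o(|X|)$. Finally, $V(H)$ can be partitioned into such paths. ∎

### 2.3 Merging cycles

**Lemma 8.** Let $F$ be a 2-factor of $H$ with $s$ cycles, none short. Let $L\le\ell$ satisfy $L\to\infty$ and $sL=o(n)$. Suppose that $a\ge1$ and $\binom sa e^{-AaL}\le n^{-4}$ for some constant $A$. Then $H\cup R_\rho$ safely has a 2-factor with fewer than $2a$ cycles, none short.

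*Proof.* Choose constants in this order: $\theta$ small, $K_0$ large, $\delta$ small, and $K\ge K_0$ large. Take $K_0$ and $K$ even. Put $r=\lfloor L/8\rfloor$ and $N=\lfloor\delta n\rfloor$. Denote the cycles of $F$ by $C_1,\dots,C_s$.

Split $R_\rho$ into two copies of $R_{\rho/2}$, and reserve the second. Call $v\in W$ a *tail* if it is the first coordinate of a pair in the first copy. Its *head* is the second coordinate of the first such pair. Vertices of $W$ are tails independently with probability at least $\varepsilon=1-e^{-\rho/2}$. Heads are independent and uniform in $W$.

**Ports.** By Lemma 7 and averaging, each $C_i$ contains a path on $L$ vertices of which at least $4L/5$ are both $K$-good and $K_0$-good. Apply Lemma 6 to these $s$ paths. One of them has $L-o(L)$ private vertices. Select those vertices, remove that path from the family, and repeat. The $K$-fans of all selected vertices are pairwise disjoint.

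We can therefore choose on each $C_i$ a set of $2r$ disjoint edges $uu'$, called *ports*, whose ends are selected, $K$-good and $K_0$-good. The *region* of a port is $T_K(u)\cup T_K(u')$. These regions are disjoint and have total size $o(n)$.

**Rotations.** Consider a spanning subgraph consisting of one or two paths and some cycles. Let $z$ be an end of a path, and let $y$ be a vertex of degree two that is not adjacent to $z$ in the subgraph. A *rotation* adds $zy$ and deletes an edge $yz'$, making $z'$ the new end:

- If $y$ lies on a cycle, delete either edge at $y$.
- If $y$ lies on the path of $z$, delete the edge at $y$ leading towards $z$.
- If $y$ lies on the other path, either edge at $y$ may be deleted.

A rotation creates no cycle and preserves the number of paths.

A *state* is a spanning subgraph consisting of some cycles of $F$ and one path, which has a *fixed end* and an *active end*. The other cycles of $F$ are *absorbed*.

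**The search.** Put $g=\lceil\log^2n\rceil$. Choose $g$ groups of $g$ edges of $F$, all vertex-disjoint, inside $W$, and outside the port regions. We describe a search for one group.

Deleting an edge of the group from $F$, and declaring one of its ends active, gives a state. Reveal which of these active ends are tails, and put the corresponding states on a stack. With probability $1-n^{-\omega(1)}$ there are at least $\varepsilon g/2$ of them. Declare the vertices of the group *spent*. We maintain two invariants:

1. Every unspent vertex has both its $F$-edges in every state on the stack, and we have not revealed whether it is a tail.
2. The active ends on the stack are distinct spent tails whose heads are unrevealed.

We perform $2N$ steps. In each step, remove the top state $\Gamma$, with active end $x$, and reveal the head of $x$. Two kinds of head are useful.

*Ordinary sites.* Let $y\in W$ have $F$-neighbours $y',y''$. Its region is $\{y\}\cup T_{K_0}(y')\cup T_{K_0}(y'')$. Call $y$ *ordinary* if $y',y''$ are $K_0$-good and its region avoids all spent vertices and all port regions. If the head is such a $y$, a rotation adding $xy$ gives a state with active end $z\in\{y',y''\}$.

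*Targets.* Let $uu'$ be an unspent port on a cycle $C_i$ of $\Gamma$. Deleting $uu'$ leaves two paths. Starting from the end $u$, make $K$ rotations, always adding the edge $v\sigma(v)$ at the moving end $v$. Whenever $\sigma(v)$ is on the path containing $x$, delete the edge leading away from $x$. These rotations follow a branch from $u$, and they are legal because the fan is proper and unspent.

The moving end is never on the same path as $x$. At least $K/2$ of its positions lie in $W$; call them *targets* for $C_i$. They are determined by $\Gamma$ before the head is revealed. If the head is a target, perform the rotations leading to it and join it to $x$. This gives a state with the same fixed end, with active end $z=u'$, and with $C_i$ absorbed.

In either case, continue from $z$ with $K_0$ rotations along a branch. These are legal because $z$ is $K_0$-good and its fan avoids the other vertices changed so far. We obtain at least $K_0/2$ states with distinct unspent active ends in $W$. Reveal which of these ends are tails. If at least two are, the step *succeeds*, and we push two of the corresponding states. Whatever the outcome, declare the region used to be spent. Any other head makes the step fail. Both invariants are preserved.

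**Making the steps independent.** Outside the port regions, at most $2N(2t_{K_0}+1)+2g$ vertices are ever spent. By Lemma 7, (c), and the choice of $\delta$, all but $3n/K_0$ vertices of $W$ are ordinary at every step.

Before revealing the head at step $t$, choose disjoint sets $Y_1,\dots,Y_s\subseteq W$ of size $q=Kr/2$. If $C_i$ is a cycle of $\Gamma$ with at least $r$ unspent ports, let $Y_i$ consist of targets for $C_i$. Otherwise let it consist of ordinary sites. This is possible because $sq=o(n)$.

Put $J_t=i$ if the head lies in $Y_i$, and $J_t=0$ if it lies in none of these sets. When $J_t=0$, accept only ordinary heads. Given the past and $J_t$, the step fails with probability at most
$$5/K_0+\Pr(\operatorname{Bin}(K_0/2,\varepsilon)\le1)\le\theta.$$
Discard successes using extra coins so that this probability is exactly $\theta$.

Let $\xi_t=1$ for success and $\xi_t=-1$ for failure, so $\xi_t$ is the change in stack height. Then $(J_t)$ and $(\xi_t)$ are independent i.i.d. sequences, with $\Pr(J_t=i)=q/|W|$ for $i\ge1$. Extend them independently after the search stops. With probability $1-n^{-\omega(1)}$, the stack never empties, and it grows by at least $N/2$ during the last $N$ steps.

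**Almost every cycle is absorbed.** Call $t$ *lasting* if $\xi_t+\dots+\xi_{t'}\ge0$ for all $t'\ge t$. In that case step $t$ succeeds, and every state pushed later descends from a state pushed at step $t$.

We claim that any $M\ge1$ prescribed times are all non-lasting with probability at most $(8\sqrt\theta)^M$. A non-lasting time begins an interval in which more than half the steps fail. Cover the prescribed times by disjoint intervals of this kind, each starting at the first prescribed time not yet covered. The cover is determined by its sequence of lengths. There are at most $2^j$ sequences with total length $j$, and each occurs with probability at most $2^j\theta^{j/2}$. Summing over $j\ge M$ proves the claim.

Call $t\le N$ a *visit* to $i$ if $J_t=i$. Fix $a$ indices in $\{1,\dots,s\}$. Their total number of visits is binomial with mean at least $\delta Kar/3$. For large $K$, the probability that each has fewer than $r$ visits is at most $e^{-AaL}$. By the claim, the probability that each has at least $r$ visits, with the first $r$ all non-lasting, is at most $(8\sqrt\theta)^{ar}\le e^{-AaL}$.

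Hence, with probability at least $1-2n^{-4}$, all but $2a-2$ indices $i$ have a lasting visit among their first $r$ visits. Ports on $C_i$ are spent only at visits to $i$, so at that visit at least $r$ remain unspent. Thus $C_i$ either was already absorbed or is absorbed at that step. It stays absorbed in every state pushed later. The final stack therefore contains at least $N/2$ states with distinct active ends and at most $2a-2$ cycles each.

**Closing the path.** Run the search separately for each group, using the same random pairs. By a union bound, all $g$ searches work with probability $1-O(n^{-3})$. Different groups have different fixed ends, so we obtain at least $gN/2$ distinct ordered pairs of ends in $W\times W$. The reserved copy of $R_{\rho/2}$ contains one of them with probability $1-e^{-\Omega(g)}$. It closes the corresponding path, which has at least $\ell$ vertices. ∎

**Corollary 9.** If $H$ has a 2-matching with at least $n-\gamma^2\rho n/300$ edges, then $H\cup R_\rho$ is safely Hamiltonian.

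*Proof.* Use three copies of $R_{\rho/3}$. Lemma 5 gives a 2-factor with $s\le n/\ell$ cycles, none short. Apply Lemma 8 with $L=\lfloor\sqrt\ell\rfloor$, $a=\lceil n/\ell^2\rceil$ and $A=1$, using $\binom sa\le(e\ell)^a$. This leaves $O(n/\ell^2)$ cycles. Apply it again with $L=\ell$, $a=1$ and $A=200B$. ∎

### 2.4 The matching and the packing

**Lemma 10.** Suppose $H$ has minimum degree at least four and a matching $M_0$ missing at most $\eta n$ vertices, where $\eta\le\gamma^2\rho/100$. Then $H\cup R_\rho$ safely has a matching of size $\lfloor n/2\rfloor$ that differs from $M_0$ in $O(\eta\log(1/\eta))n$ edges.

*Proof.* Suppose the current matching $M$ misses $s\ge2$ vertices, and put a token on each. A token at $x$ moves by replacing an edge $yz\in M$ by an edge $xy\in H$. If two tokens become adjacent in $H$, we can augment the matching.

Let $S_0$ consist of at least $s-1$ token positions. Let $S_j$ be the set of vertices reachable by moving one of these tokens at most $j$ times. If no augmentation arises within $j$ moves, then
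$$S_j\cup N_H(S_j)\subseteq S_{j+1}\cup M(S_{j+1}),$$
where $M(S)$ is the set of $M$-partners of $S$. Indeed, a neighbour of the token either still has its original partner, to which the token can move next, or it or its original partner has already held the token.

If $|S|\le\gamma n/3$, then (a) shows that $S\cup N_H(S)$ spans at least $4|S|-e(S)\ge2.9|S|$ edges. By (a) again, it has at least $2.6|S|$ vertices. Thus $|S_{j+1}|\ge1.3|S_j|$ until $|S_j|>\gamma n/3$. Within $O(\log(n/s))$ moves we either augment or reach $\gamma n/6$ positions in $W$. For each such position, repeat with the other $s-1$ tokens.

So either we can augment directly, or the next random pair allows an augmentation with probability at least $\gamma^2/36$. In both cases $O(\log(n/s))$ edges change. Apply Chernoff's bound and sum over $s\le\eta n$. ∎

*Proof of Theorem 4.* Split $R_\rho$ into $k$ equal parts. Let $M$ be the given $(k-1)$-matching, and put $j=\lfloor(k-1)/2\rfloor$.

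Suppose first that $k$ is even. By König's edge-colouring theorem, the bipartite double cover of $M$ has a matching of size at least $n-\rho^{3/2}n$. This corresponds to a partition of the vertices into directed cycles and at most $\rho^{3/2}n$ directed paths, all using edges of $M$. Take alternate edges, losing at most one vertex per path or odd cycle. By (b), we get a matching $M_0\subseteq M$ missing at most $2\rho^{3/2}n$ vertices.

Lemma 10 gives a nearby matching $M^*$ of size $\lfloor n/2\rfloor$. Remove $M_0\cup M^*$ from $M$, together with one edge at each vertex that still has degree $k-1$. If $k$ is odd, put $M^*=\emptyset$ and leave $M$ unchanged.

Now $M$ has maximum degree at most $2j$. By Petersen's theorem it splits into 2-matchings $M_1,\dots,M_j$. Each has $n-O(\rho^{3/2}\log(1/\rho))n$ edges.

We construct Hamilton cycles $Q_1,\dots,Q_j$ in turn, with $Q_i$ avoiding
$$D_i=M^*\cup Q_1\cup\dots\cup Q_{i-1}\cup M_{i+1}\cup\dots\cup M_j.$$
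This graph has maximum degree at most $k-3$. So $H-D_i$ has minimum degree at least three and contains $M_i$. For small $\rho$, Corollary 9 applies to it with a fresh copy of $R_{\rho/k}$.

We must also discard the random pairs that lie in $D_i$. For a Poisson process, this is the same as conditioning on there being none. That event has probability bounded below, so the failure probability remains $O(n^{-3})$. ∎

## 3. Proof of Theorem 2

Let $D$ be Poisson$(\lambda)$ conditioned to be at least $k$, with $\lambda$ chosen so that $\mathbb ED=2m/n$. Take $n$ independent copies conditioned to sum to $2m$, and form the configuration multigraph with these degrees. Conditioned on being simple, it is $G=G^{\delta\ge k}_{n,m}$ (see [7]). The first conditioning event has probability $\Theta(n^{-1/2})$. The second has probability bounded below [13].

### 3.1 Sparsity

For some constant $C$ and every edge set $E_0$,
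$$\Pr(E_0\subseteq G)\le(C/n)^{|E_0|}.\tag{1}$$
Indeed, if $E_0$ has degrees $a_v$, its probability in the configuration model is at most $(e/m)^{|E_0|}\prod_v(d_v)_{a_v}$, where $(d)_a$ is a falling factorial. Also $\mathbb E(D)_a\le C_0^a$ for a constant $C_0$. By the local limit theorem, conditioning on the degree sum costs a bounded factor if $E_0$ touches at most $n/2$ vertices. Otherwise it costs $O(\sqrt n)\le2^{|E_0|}$.

**Lemma 11.** For large $B$, a random graph satisfying (1) is $B$-sparse with probability $1-O(1/B)-o(1)$.

*Proof.* The expected number of $u$-vertex subtrees is at most $n(eC)^u$. So (S2) fails with probability $O(1/B)$, by Markov's inequality.

The expected number of $u$-sets spanning at least $u+j$ edges is at most $C_1^u(C_1u/n)^j$, for a constant $C_1$. Let $B\ge C_1^2$ and $u\le n/B$, and let $j$ be the least integer exceeding $Bu/\log(n/u)$. The bound is then at most $C_1^ue^{-Bu/4}(u/n)^{1/4}$, which sums to $o(1)$. ∎

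### 3.2 A large $(k-1)$-matching survives thinning

Anastos [3] found almost perfect $(k-1)$-matchings in $G$ by a greedy algorithm. We need a robust version, which we derive from a theorem of Salez.

For a degree distribution $D$ with mean $\mu$, let $D^*+1$ have the size-biased distribution. Put
$$\varphi(t)=\Pr(\operatorname{Bin}(D^*,t)<b),\qquad \psi(t)=\Pr(\operatorname{Bin}(D,t)\le b),$$
$$\Phi(t)=2b-b\psi(t)-b\psi(\varphi(t))+\mu\,\varphi(t)\,\varphi(\varphi(t)).$$

**Salez's theorem** [19, Theorem 1]. Suppose graphs with $n$ vertices and $O(n)$ edges converge locally to the unimodular Galton–Watson tree with degree distribution $D$. Then their maximum $b$-matchings have size $(\min_{[0,1]}\Phi+o(1))n/2$. Every minimiser satisfies $\varphi(\varphi(t))=t$.

**Lemma 12.** Mark each edge of $G$ independently with a small fixed probability $\varepsilon$. With probability $1-n^{-\omega(1)}$, the unmarked edges contain a $(k-1)$-matching of size $(k-1)n/2-O(\varepsilon^2)n$.

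*Proof.* Put $b=k-1\ge2$, and let $D$ be the limiting truncated Poisson distribution. The function $\mathbb E\min(b,\operatorname{Bin}(D,t))$ equals $b(1-\psi(t))+\mu t\varphi(t)$ and has derivative $\mu\varphi(t)$. Hence
$$\Phi(t)=\mathbb E\min\big(b,\operatorname{Bin}(D,\varphi(t))\big)+b(1-\psi(t))\tag{2}$$
and $\Phi'(t)=\mu\varphi'(t)(\chi(t)-t)$, where $\chi=\varphi\circ\varphi$. In our case
$$\varphi(t)=1-\frac{\Pr(\operatorname{Po}(\lambda t)\ge b)}{\Pr(\operatorname{Po}(\lambda)\ge b)}.$$
So $\Phi(0)=\Phi(1)=b$, and $-\varphi'$ is a positive multiple of $t^{b-1}e^{-\lambda t}$. On $(0,1)$, the Schwarzian derivative of $\varphi$ is
$$\Big(\frac{\varphi''}{\varphi'}\Big)'-\frac12\Big(\frac{\varphi''}{\varphi'}\Big)^2=-\frac{b-1}{t^2}-\frac12\Big(\frac{b-1}t-\lambda\Big)^2<0.$$
Negativity of the Schwarzian is preserved by composition, and for $\chi$ it means that $(\chi')^{-1/2}$ is strictly convex. Thus $\chi'=1$ at most twice, and $\chi$ has at most three fixed points. Both $0$ and $1$ are fixed, with derivative zero. It follows that $\Phi$ first strictly increases and then strictly decreases. In particular, $\Phi>b$ on $(0,1)$.

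The unmarked graph has limiting degree distribution $\operatorname{Bin}(D,1-\varepsilon)$. Its functions satisfy $\varphi_\varepsilon(t)=\varphi((1-\varepsilon)t)$ and $\Phi_\varepsilon\to\Phi$ uniformly as $\varepsilon\to0$. So any minimiser $t$ of $\Phi_\varepsilon$ is close to $0$ or $1$. Since $\varphi_\varepsilon(\varphi_\varepsilon(t))=t$, the defining formula shows that $\varphi_\varepsilon(t)$ is also a minimiser. We may therefore take $t$ close to $0$.

Now $1-\varphi_\varepsilon(t)=O(t^2)$, so $t=\varphi_\varepsilon(\varphi_\varepsilon(t))=O(\varepsilon+t^2)$. Thus $t=O(\varepsilon)$. Formula (2) for the thinned distribution, together with $D\ge b+1$, gives
$$\Phi_\varepsilon(t)\ge\mathbb E\min\big(b,\operatorname{Bin}(D,1-O(\varepsilon))\big)\ge b-O(\varepsilon^2).$$

Outside an event of probability $n^{-\omega(1)}$, the empirical degree distribution converges to $D$. Given such degrees, the unmarked configuration graph converges locally in probability to the tree in Salez's theorem. Switching two pairs or changing one mark alters the maximum size of a $b$-matching by $O(1)$. Azuma's inequality gives the stated probability. ∎

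### 3.3 Reserving random edges

**Proposition 13.** For every fixed $B$, the probability that $G$ is $B$-sparse and lacks $\mathcal A_k$ is $O(n^{-3})$.

*Proof.* We reserve edges in the manner of [7, 14]. Mark edges as in Lemma 12. Let $W$ be the set of vertices with at least $k$ unmarked edges, let $R^*$ be the set of marked edges inside $W$, and put $H=G-R^*$. Then $H$ has minimum degree at least $k$ and contains every unmarked edge.

Suppose $G$ is $B$-sparse. Before marking, fix $k$ edges at each vertex. If a $u$-set has more than $\beta u$ vertices outside $W$, then at least $\beta u/2$ of its at most $ku$ fixed edges are marked. So the condition on connected sets in (S3) fails with probability at most
$$\sum_{u\ge\ell}n\big(B2^k\varepsilon^{\beta/2}\big)^u=O(n^{-3})$$
for small $\varepsilon$. Applying this condition to the components gives $|W|\ge(1-\beta)n$. Thus $(G,W)$ is tame.

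At least $2m-kn=\Omega(n)$ half-edges belong to vertices of degree greater than $k$. Except with exponentially small probability, $\Omega(n)$ edges join two such vertices. Each of these lies in $R^*$ with probability at least $\varepsilon(1-\varepsilon)^{2k}$. Changing the mark of $uv$ changes $|R^*|$ by at most $d(u)+d(v)$. By (c) and McDiarmid's inequality, $|R^*|\ge2\rho n$ except with exponentially small probability, where $\rho=\kappa\varepsilon$ and $\kappa>0$ does not depend on $\varepsilon$.

Given $H$ and its marks, $R^*$ is a uniform set of $m-e(H)$ non-edges of $H$ inside $W$. When $m-e(H)\ge2\rho n$, we can therefore couple so that $G\supseteq H\cup R_\rho$, except with exponentially small probability. For small $\varepsilon$, the defect $O(\varepsilon^2)n$ in Lemma 12 is less than $\rho^{3/2}n$. Theorem 4 applies. ∎

Theorem 2 follows from Lemma 11 and Proposition 13 by letting $B\to\infty$. By passing to subsequences, the probability in Proposition 13 is $o(n^{-2})$ uniformly for $m/n$ in a compact subset of $(k/2,\infty)$.

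## 4. Proof of Theorem 1

Let $C=C(k)$ be large. For $t\le n\log n$, put $p=t/\binom n2$. The probability of an event in $G_t$ is at most $O(\sqrt t)$ times its probability in $G(n,p)$.

### 4.1 Times $t\le Cn$

The graph $G_{Cn}$ satisfies (1), with a different constant. If it is $B$-sparse, then every nonempty core up to time $Cn$ has $n'\ge\gamma n$ vertices, and is $(B/\gamma)$-sparse as an $n'$-vertex graph. In particular we may assume $t\ge\gamma n$.

Given its vertex set, the core of $G(n,p)$ is $G(n',p)$ conditioned on minimum degree at least $k$. Let $a_m$ be the conditional probability that it has $m$ edges. Consider a graph with $m+1$ edges and minimum degree at least $k$. At most $(k+1)(m+1-kn'/2)$ of its edges have both ends of degree greater than $k$. Double counting additions and deletions of an edge gives
$$\frac{a_{m+1}}{a_m}\ge\frac{p\left(\binom{n'}2-m\right)}{(k+1)(m+1-kn'/2)}\ge2$$
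for $kn'/2\le m\le kn'/2+2\kappa n$, with a suitable $\kappa=\kappa(B,k)>0$. So the core has at least $kn'/2+\kappa n$ edges, except with exponentially small probability. This transfers to every $G_t$.

Given its vertex set and number of edges, the core of $G_t$ is uniform among graphs of minimum degree at least $k$. Apply Proposition 13, sum over $t\le Cn$, and let $B\to\infty$.

### 4.2 Times $t>Cn$

Whp $G_{\lfloor n\log n\rfloor}$ has minimum degree at least $k$. From then on the core is the whole graph, and $\mathcal A_k$ is preserved by adding edges. So assume $t\le n\log n$, and put $d=np$ and $u_0=\log n/\sqrt d$.

Let $\mathcal E_t$ be the property that $e(U)\le|U|$ whenever $|U|\le u_0$. On each dyadic interval of times, a first moment bound shows that some $G_t$ lacks $\mathcal E_t$ with probability at most $n^{-1+o(1)}O(d)^{u_0}\le n^{-1/2}$. It therefore suffices to prove that, with probability $1-O(n^{-3})$, either $G=G(n,p)$ lacks $\mathcal E_t$ or its core has $\mathcal A_k$.

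Generate $G$ from $G'=G(n,p/2)$ and an independent Poisson process of uniform pairs. Let $W$ be the vertex set of the $k$-core of $G'$. Except with exponentially small probability, $|W|\ge0.95n$. Otherwise the first $\lceil n/20\rceil$ vertices removed in forming the core would send fewer than $kn$ edges to the rest, which a union bound excludes.

Reveal the Poisson pairs not inside $W$, and let $H$ be the core of the revealed graph. The core of $G$ has the same vertex set as $H$. It equals $H\cup R_\rho(W)$ with $\rho\ge d/5$.

With probability $1-O(n^{-3})$, the following holds.

**(E)** If $U$ is connected in $G$, $u_0<|U|\le0.6n$, and $S\subseteq U$ has size at least $|U|/3$, then more than $k|U|$ edges of $G'$ join $S$ to the complement of $U$.

Indeed, for $|U|=u$ the expected number of these edges is at least $du/15$. So (E) fails with probability at most $\sum_{u>u_0}n(2ed)^ue^{-du/120}$.

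Assume (E) and $\mathcal E_t$. Let $D$ be any graph of maximum degree at most $k-3$, and let $H'$ be any graph between $H-D$ and the core of $G$. We claim:

**(E′)** If $U$ is connected in $H'$, $|U|>u_0$, $|S|\ge|U|/3$ and $S\cup N_{H'}(S)\subseteq U$, then $|U|>0.55n$.

To see this, let $Y$ be the union of the components of $G-V(H)$ adjacent to $U$. Then $|Y|\le0.05n$. The vertex deletions that form the core show that at most $k|Y|$ edges meet $Y$. Now apply (E) to $S\cup Y\subseteq U\cup Y$.

Every component of $H'$ has more than $u_0$ vertices, by $\mathcal E_t$. Taking $S=U$ in (E′) shows that $H'$ is connected.

Suppose $H'$ is not Hamiltonian. Fix one end of a longest path, and let $S$ be the set of other ends obtainable by rotations. The set $U=S\cup N_{H'}(S)$ is connected, and Pósa's lemma [18] gives $|U|<3|S|$.

We show that $|U|>u_0$; compare Frieze and Pittel [12]. The ends and pivots induce a connected graph of minimum degree at least two. If $|U|\le u_0$, this graph is a cycle $Z$. Let $z$ be the first vertex of $Z$ along the path from its fixed end. Rotations change only edges of $Z$, so $z$ is never the moving end.

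Rotate indefinitely, never reinserting the edge just deleted. This is possible at minimum degree three. The inserted and deleted edges trace a walk that goes round $Z$ in one direction. Each arrival at $z$ is by an insertion. So the same edge is inserted twice without being deleted in between, a contradiction.

By (E′), $|S\cap W|\ge n/10$. Fix each of these ends in turn and rotate the other end. This gives at least $n^2/200$ pairs in $W\times W$ outside $D$, each of which either makes $H'$ Hamiltonian or lengthens its longest path.

Reveal the pairs of $R_\rho$ one at a time. As long as the preceding conclusion holds, each pair makes such progress with probability at least $1/200$. At most $n$ successes give a Hamilton cycle avoiding $D$. For large $C$, Chernoff's bound lets us do this $k$ times in succession, with exponentially small failure probability.

For even $k$, first find a Hamilton cycle and keep only a maximum matching from it. Then, for either parity, find $\lfloor(k-1)/2\rfloor$ Hamilton cycles, each time taking $D$ to be the union of everything kept so far. This union always has maximum degree at most $k-3$. Theorem 1 follows. ∎

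## 5. Proof of Theorem 3

We use a Tutte-type gadget graph $\widehat G$. The *gadget* of a vertex $v$ consists of vertices $v_1,v_2$ and a vertex $e_v$ for each edge $e\ni v$. The edges of $\widehat G$ are the edges $v_1v_2$, the edges $e_ue_v$ for $e=uv$, and the *spokes* $e_vv_1,e_vv_2$.

A subgraph of $G$ with all degrees in $\{0,2\}$ gives a perfect matching of $\widehat G$: use spokes for its edges, $e_ue_v$ for unused edges, and $v_1v_2$ for unused vertices. For an integer $K\ge1$, define
$$\Pi_K(G)=\max_M\Big(\tfrac12\,\#\{\text{spokes in }M\}-K\,\#\{\text{vertices missed by }M\}\Big),$$
where $M$ ranges over matchings of $\widehat G$. Then $0\le\Pi_K\le n$, and $\Pi_K$ is nonincreasing in $K$. Adding or deleting an edge of $G$ changes it by $O(K)$.

An optimal $M$ misses at most $n/K$ vertices. Keep the edges $e=uv$ for which both $e_u$ and $e_v$ are covered by spokes. Every other spoke of $M$, at $e_v$ say, leaves $e_u$ uncovered. It follows that:

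**(P)** $G$ has a 2-matching with at least $\Pi_K(G)$ edges and at most $n/K$ vertices of degree one.

From now on $G=G(n,c/n)$.

**Lemma 14.** $\Pi_K(G)/n$ converges in probability to a continuous function $f_K(c)$.

*Proof.* The quantity $\Pi_K+K|V(\widehat G)|$ is the maximum weight of a matching when spokes have weight $2K+\frac12$ and other edges have weight $2K$. For bounded degrees, this can be approximated locally [17]. We recall the argument.

In each round, give independent random labels to all paths and cycles of length at most $r$ whose symmetric difference with the current matching is a heavier matching. Apply those whose label beats every other one they meet.

Suppose the current weight is at least $\varepsilon n$ below the optimum. Delete $O(n/r)$ edges from an optimal matching so that its symmetric difference with the current matching has components of length at most $r$. For large $r$, $\Omega(n)$ of these components are improvements. So the round gains $\Omega(n)$ in expectation. After boundedly many rounds, the expected weight is within $2\varepsilon n$ of the optimum. This expectation is a sum of bounded functions of neighbourhoods of bounded radius.

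Now delete the edges at vertices of $G$ of degree greater than $\Delta$. The resulting change in $\Pi_K/n$ is whp arbitrarily small for large $\Delta$. Convergence follows from the local convergence of $G$ to the Poisson Galton–Watson tree. The $O(K)$ bound for changing one edge shows that $f_K$ is Lipschitz. ∎

Define $f=\inf_Kf_K$.

**Lemma 15 (rounding).** For each $K$, whp $\operatorname{LP}(G)\le\Pi_K(G)+o(n)$.

*Proof.* Given a feasible $x$, define a fractional perfect matching of $\widehat G$ by
$$z(v_1v_2)=1-x(v)/2,\qquad z(e_ue_v)=1-x_e,\qquad z(e_vv_i)=x_e/2.$$
Fix $g$, and delete the gadgets of vertices lying on cycles of length at most $g$. Whp this removes $o(n)$ vertices.

We claim that, on what remains, $(1-1/g)z$ is a convex combination of matchings. By Edmonds' theorem [10], it suffices to show that its total on the edges inside any connected odd set $U$ is at most $(|U|-1)/2$. For $|U|>g$, this follows from the degree constraints.

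For $|U|\le g$, the vertices of $G$ whose gadgets meet $U$ induce a tree. At each such $v$, the constraints $2x_e\le x(v)\le2$ say that $(x_e)_{e\ni v}$ is the vector of marginals of a random set of zero or two edges. Glue these distributions along the tree, and assign the two chosen edges at $v$ to $v_1,v_2$ at random. This gives a random matching with marginals $z$ inside $U$, which proves the claim.

We thus have a random matching that misses $O(n/g)+o(n)$ vertices in expectation. Half its expected number of spokes is at least $(1-1/g)\sum_ex_e-o(n)$. Let $g\to\infty$. ∎

**Lemma 16 (repair).** Let $I\subset(1,\infty)$ be compact and let $0<\delta<1$. There is $\eta>0$ such that, for each $c\in I$, whp every 2-matching $F$ of $G$ with at most $\eta n$ vertices of degree one satisfies $e(F)\le\operatorname{LP}(G)+3\delta n$.

*Proof.* The *kernel* $\mathcal K$ is the multigraph obtained from the 2-core of the giant component by suppressing vertices of degree two. Its edges correspond to paths of $G$, called *threads*.

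Ding, Lubetzky and Peres [9] proved that any property holding whp in the following model also holds whp for the giant. Let $c^*<1$ satisfy $c^*e^{-c^*}=ce^{-c}$. Take $n$ independent Poisson variables with a common Gaussian mean $\mathcal N(c-c^*,1/n)$, retain those that are at least three, and condition their sum to be even. Form the configuration multigraph with these degrees. Replace its edges by paths with independent Geometric$(1-c^*)$ lengths. Attach an independent Poisson$(c^*)$ Galton–Watson tree to every vertex.

The rest of $G$ is a subcritical random graph. So whp the following hold, with constants uniform over $I$:

- $\mathcal K$ has $\Theta(n)$ vertices, and $\sum_{v\in\mathcal K}a^{d(v)}\le C_an$ for each fixed $a$;
- the squared sizes of the components of $G-V(\mathcal K)$ sum to $O(n)$.

Here and below, degrees and distances refer to $\mathcal K$, and loops count twice. By Cauchy–Schwarz, any $\zeta n$ of these components, or any $\zeta n$ threads, have total size $O(\sqrt\zeta)n$.

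Trim each path of $F$ to the part between its first and last kernel vertices, and discard components without kernel vertices. For small $\eta$ this loses at most $\delta n$ edges, since cycles outside the giant cover $o(n)$ vertices. What remains is a union of threads. It is a 2-matching $F'$ of $\mathcal K$ with at most $\eta n$ vertices of degree one.

For each kernel edge, put
$$h_e=\min_{v\in\mathcal K}\frac{(3/2)^{\operatorname{dist}(e,v)}}{d(v)},$$
where distance is measured from the nearer end of $e$. Then $h(v)\le1$, and the values on adjacent edges differ by a factor of at most $3/2$. Since all degrees are at least three,
$$h(v)-2h_e\ge h_e/3\qquad\text{whenever }v\in e.\tag{3}$$
We use this slack to fade $F'$ out near its loose ends.

Take a large integer $r\ge3/\delta$. Let $Z$ consist of the degree-one vertices of $F'$ and the ends of all edges with $h_e<3/(\delta r)$. Set
$$\phi_e=\min\{1,\operatorname{dist}(e,Z)/r\},\qquad x_e=(1-\delta)\phi_e\mathbf 1_{e\in F'}+\delta h_e.$$
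Clearly $x_e\le1$ and $x(v)\le2$. If $v\in Z$, then $\phi$ vanishes on the edges at $v$, and (3) gives $2x_e\le x(v)$. If $v\notin Z$, then $v$ has zero or two $F'$-edges, whose $\phi$-values differ by at most $1/r$. Hence
$$x(v)-2x_e\ge-1/r+\delta h_e/3\ge0.$$
Give each edge of a thread the value of its kernel edge, and give all other edges of $G$ the value zero. This vector is feasible for $\operatorname{LP}(G)$.

It remains to show that the threads with $\phi_e<1$ have total length at most $\delta n$. It suffices to make their number at most $\zeta n$, for a suitably small $\zeta=\zeta(\delta,I)$. Each such edge is of one of two types:

1. it lies within distance $r+\log_{3/2}d(v)$ of a vertex $v$ with $d(v)>\delta r/3$;
2. it lies within distance $r$ of a degree-one vertex of $F'$.

In the configuration model, the expected number of edges within distance $j$ of $v$ is at most $d(v)C^{j+1}$, for a constant $C$. In type 1 we have $r<3d(v)/\delta$. So, for some $a=a(\delta,I)$, the expected number of edges of type 1 is at most
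$$\sum_{d(v)>\delta r/3}a^{d(v)}\le2^{-\delta r/3}C_{2a}n.$$
This is less than $\zeta n/4$ for large $r$. The count is also concentrated. The part due to vertices of degree at most $\Delta$ obeys a law of large numbers by local convergence, and the expected remainder, divided by $n$, tends to zero as $\Delta\to\infty$. So whp there are at most $\zeta n/2$ edges of type 1.

Now fix $r$. Since $\sum_v d(v)^2=O(n)$, a sufficiently small $\eta$ ensures that there are at most $\zeta n/2$ edges of type 2, for every $F$. Therefore
$$\operatorname{LP}(G)\ge(1-\delta)(e(F)-2\delta n)\ge e(F)-3\delta n.\qquad∎$$

*Proof of Theorem 3.* By (P) and Lemmas 14–16, we have $f\le f_K\le f+3\delta$ on $I$ whenever $K\ge1/\eta$. Thus $f_K\to f$ uniformly on compact sets, and $f$ is continuous. The indicator of a cycle is feasible, so Lemma 15 gives, whp,
$$\operatorname{circ}(G)\le\operatorname{LP}(G)\le(f(c)+o(1))n.$$

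For the lower bound, fix $1<c'<c$ and $\delta>0$. We may assume $f(c')>2\delta$. Expose $G(n,c'/n)$ first. Let $J$ be large, and apply (P) with $K$ much larger than $J/\delta$. The resulting 2-matching has at most $n/K$ nontrivial paths. It has $o(n)$ cycles, since the graph has $o(n)$ cycles of each fixed length. So whp we can cut from it $m\ge(f(c')-2\delta)n/J$ disjoint paths with $J$ vertices each. Orient each path.

Expose the remaining edges of $G$, which have density at least $(c-c')/n$. Draw an arc from one path to another if a new edge joins the last $\lfloor\delta J\rfloor$ vertices of the first to the first $\lfloor\delta J\rfloor$ vertices of the second. This is a binomial random digraph on $m$ vertices whose mean degree tends to infinity with $J$.

A binomial random digraph of sufficiently large constant mean degree whp has a directed cycle through at least $(1-\delta)m$ vertices [15]. Hence whp
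$$\operatorname{circ}(G)\ge(1-\delta)(1-2\delta)(f(c')-2\delta)n.$$
Let $\delta\to0$ and then $c'\to c$, using the continuity of $f$. ∎
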